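\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Af}{\mathbb A}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\Dec}{Dec}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Scale-free Littlewood--Paley inequalities and Hardy spaces related to symmetric cones}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\Omega$ be an irreducible symmetric cone of rank $r\ge2$ in $\R^n$. We prove that any $N$ blocks of its Whitney decomposition, whatever their positions, satisfy an $\ell^2$ decoupling inequality with constant $C_\e N^\e$ for $2\le p\le 2n/(n-r)$. This determines, for every $p$ and every such cone, the critical exponent $s$ in the Littlewood--Paley inequality $\|\sum f_j\|_p\le C(\sum\|f_j\|_p^s)^{1/s}$ of B\'ekoll\'e, Bonami, Garrig\'os and Ricci. Their estimate for the Fourier--Laplace extension on Besov spaces then passes from Bergman weights to arbitrary measures on the closed cone. In particular it holds for Hardy spaces, with the optimal critical index. The proof rests on an entropy inequality for positive functions with spectrum in a thin wedge.
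\end{abstract}

\section{Introduction}

Throughout, $\Omega$ is an irreducible symmetric cone of rank $r\ge2$ in an $n$-dimensional Euclidean space $V$, with determinant $\Delta$ and tube domain $T_\Omega=V+i\Omega$. The reader may keep in mind the light-cone $\Lambda_n$, of rank $2$, or the cone of positive definite $r\times r$ matrices. We write $B_R(\xi)$ for the balls of the invariant distance and fix a maximal $1$-separated set $\{\xi_j\}\subset\Omega$. The balls $B_2(\xi_j)$ replace the dyadic intervals of the half-line.

With a smooth partition of unity $\{\widehat\psi_j\}$ adapted to these balls, B\'ekoll\'e, Bonami, Garrig\'os and Ricci \cite{BBGR} compare the Besov and Bergman norms
\[
\|f\|_{B^{p,q}_\nu}^q=\sum_j\Delta(\xi_j)^{-\nu}\|f*\psi_j\|_p^q,\qquad
\|F\|_{A^{p,q}_\nu}^q=\int_\Omega\|F(\cdot+iy)\|_p^q\,\Delta(y)^{\nu-\frac nr}dy .
\]
Let $\mathcal D_\Omega$ be the class of Schwartz functions with compact spectrum in $\Omega$, which is dense in $B^{p,q}_\nu$. Put $\mathcal L\widehat f(z)=\int e^{i(z|\xi)}\widehat f(\xi)\,d\xi$ and $q_\nu=1+\nu/(\frac nr-1)$. Their main result \cite[Theorems 1.7, 1.8]{BBGR} identifies $B^{p,q}_\nu$ with the boundary values of $A^{p,q}_\nu$ for $\nu>\frac nr-1$ and $q<\min\{p,p'\}q_\nu$. The difficult half is
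\begin{equation}\label{ext}
\|\mathcal L\widehat f\|_{A^{p,q}_\nu}\le C\|f\|_{B^{p,q}_\nu},\qquad f\in\mathcal D_\Omega .
\end{equation}
It is deduced from the case $s=\min\{p,p'\}$ of
\begin{equation}\label{LP}
\Big\|\sum_jf_j\Big\|_p\le C\Big(\sum_j\|f_j\|_p^s\Big)^{1/s},\qquad \operatorname{Supp}\widehat f_j\subset B_2(\xi_j),
\end{equation}
and the best exponent $s$ is left open in \cite[Remark 4.10]{BBGR}.

The goal of this paper is to find the critical value of $s$. Let
\[
p_c=\frac{2n}{n-r},\qquad
s_p=\begin{cases}p,&1\le p\le2,\\ 2,&2\le p\le p_c,\\ 2p/(2p-p_c),&p_c\le p<\infty.\end{cases}
\]

\begin{theorem}\label{th1}
Let $1\le p,s<\infty$. Inequality \eqref{LP} holds when $s<s_p$ and fails when $s>s_p$. For $s=s_p$ it holds if $p\le2$ and fails if $p\ge p_c$.
\end{theorem}

Only the case $s=2$, $2<p<p_c$ is missing, and we do not decide it. Since \eqref{LP} has no loss near $\partial\Omega$, it controls each slice $F(\cdot+iy)$ uniformly in $y\in\overline\Omega$. In the next statement $A^{p,q}_0$ stands for the Hardy space $H^p(T_\Omega)$, normed by $\sup_y\|F(\cdot+iy)\|_p$. Note that $q_0=1$.

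\begin{theorem}\label{th2}
Let $1\le p,q<\infty$.
\begin{enumerate}
\item If $q<s_p$, there are $C,\gamma>0$ such that, for every positive measure $\mu$ on $\overline\Omega$ and every $f\in\mathcal D_\Omega$,
\[
\int\|\mathcal L\widehat f(\cdot+iy)\|_p^q\,d\mu(y)\le C\sum_j\Big(\int e^{-\gamma(y|\xi_j)}d\mu(y)\Big)\|f*\psi_j\|_p^q .
\]
\item Let $\nu=0$ or $\nu>\frac nr-1$. Then \eqref{ext} holds for $q<s_pq_\nu$ and fails for $q>s_pq_\nu$. For $p\ge p_c$, the extension maps $B^{p,q}_0$ boundedly into $H^p(T_\Omega)$ if and only if $q<s_p$.
\end{enumerate}
\end{theorem}

By \cite[Theorem 1.9 and \S4.3]{BBGR} it follows that, for $\nu>\frac nr-1$ and $1<p,q<\infty$, the Bergman projector $P_\nu$ is bounded on $L^{p,q}_\nu$ exactly when $(s_{p'}q_\nu)'<q<s_pq_\nu$. For light-cones this consequence is known. It was derived in \cite{BN,BGN} from the decoupling theorem of Bourgain and Demeter \cite{BD}; see also \cite{CP}. Bergman weights can absorb a loss $\Delta(\xi_j)^{-\e}$ in \eqref{LP}, which is what decoupling provides. The Hardy space cannot, and Theorem \ref{th1} requires a constant that does not see the sizes of the blocks. This is our central estimate.

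\begin{theorem}\label{th3}
Let $2\le p\le p_c$ and $R,\e>0$. For any set of $N$ indices $j$ and functions $f_j\in L^p$ with spectrum in $B_R(\xi_j)$,
\[
\Big\|\sum_jf_j\Big\|_p\le C N^\e\Big(\sum_j\|f_j\|_p^2\Big)^{1/2},\qquad C=C(\Omega,p,R,\e).
\]
\end{theorem}

Estimates of this kind are recent. Cushman, Demeter and Wu obtained them for the additive energy of points on convex curves \cite{CDW1}, and then for the parabola in $L^6$ and for sectors of the boundary of $\Lambda_3$ in $L^4$ \cite{CDW2}; for this cone $p_c=6$. Additive energy on surfaces is studied in \cite{JW}. The preprint \cite{Loss} removes the loss altogether, below the critical exponent, for positively curved hypersurfaces. The boundary of a cone has flat directions. The usual way to handle them \cite{PS} costs $\delta^{-\e}$, where $\delta$ is the smallest width, and $\delta$ is not controlled by $N$. We therefore work on the cone itself.

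We conclude with a word on the proof. After an induction on the rank, the blocks are arranged in a tree. Where the tree branches quickly, $\delta^{-\e}$ is a small power of the number of branches and \cite{BD} suffices. Where it branches slowly, we prove decoupling for all $p<\infty$ (\S4). There we use the broad--narrow method of Bourgain and Guth \cite{BG} and an induction on the dimension of a flat containing the velocities; a reduction of the latter kind also appears in \cite{Loss}. As in the high--low method \cite{GMW}, the broad part is estimated through the spectrum of the squared modulus of a partial sum. The new tool is Proposition \ref{wedge}. Its proof is inspired by heat flow monotonicity \cite{BCT} and by multiscale entropy arguments as in \cite{Ho}.

\section{Parabolic coordinates on the cone}

\subsection{Background on symmetric cones}

The following facts are in \cite[Ch.~IV, VI]{FK}. Let $\mathbf c$ be a primitive idempotent of the Jordan algebra $V$, with Peirce decomposition $V=V_0\oplus V_{1/2}\oplus\R\mathbf c$. The cone $\Omega_0$ of $V_0$ is irreducible of rank $r-1$. We identify $V_{1/2}$, with the inner product $\langle\cdot,\cdot\rangle=\frac12(\cdot|\cdot)$, with $\R^m$. Here $m=2(\frac nr-1)$, so $p_c=2+4/m$. For $A\in V_0$ and $v\in\R^m$ we write $Av$ for twice the Jordan product. This operator is symmetric, and it is positive definite if $A\in\Omega_0$. Put
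\[
\xi(A,v,\varsigma)=(A,\;Av,\;\langle Av,v\rangle+\varsigma),\qquad A\in\Omega_0,\ v\in\R^m,\ \varsigma\in\R .
\]
Then $\Omega$ consists of the points with $\varsigma>0$. For a closed ball $B=B(v_B,\rho)\subset\R^m$, the map
\[
T_B:\ \xi(A,v,\varsigma)\mapsto\xi(A,v_B+\rho v,\rho^2\varsigma)
\]
is a linear automorphism of $\Omega$. So are the quadratic representations $P(A+\mathbf c)$, $A\in\Omega_0$, which respect the Peirce decomposition and act transitively on $\Omega_0$. Finally, for each $v_*\in\R^m$,
\begin{equation}\label{form}
\xi(A,v,\varsigma)\mapsto\langle A(v-v_*),v-v_*\rangle+\varsigma
\end{equation}
is a linear form in $\xi$.

\subsection{Decoupling constants and the covering lemma}

Let $2\le p<\infty$. For finitely many compact sets $\Theta_i$, let $\Dec\{\Theta_i\}$ be the best constant in $\|\sum f_i\|_p\le C(\sum\|f_i\|_p^2)^{1/2}$ for $f_i$ with spectrum in $\Theta_i$. It is subadditive when a family is split into classes, and submultiplicative when its members are gathered into groups. By Fubini's theorem it is at most the constant of any linear image of the family. The Marcinkiewicz multiplier theorem and Khintchine's inequality then give:
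\begin{equation}\label{lac}
\parbox{0.85\textwidth}{If a linear form maps the $\Theta_i$ into intervals of $[0,\infty)$, and each $[2^l,2^{l+1}]$ meets $O(1)$ of these intervals, then $\Dec\{\Theta_i\}=O(1)$.}
\end{equation}

Fix a compact set $\cA\subset\Omega_0$. For $E\subset\R^m\times[0,\infty)$ let
\[
\Theta(E)=\{\xi(A,v,h^2):A\in\cA,\ (v,h)\in E\},
\]
and for a ball $B$ of radius $\rho$ let $\widehat B=B\times[0,\rho]$. A family of compact sets $E_i\subset\widehat B_i$, $B_i=B(v_i,\rho_i)$, is \emph{admissible} with constant $c$ if $\dist(E_i,E_j)\ge c\max\{\rho_i,\rho_j\}$ for $i\ne j$. Balls are \emph{$Z$-separated} if $|v_i-v_j|\ge Z\max\{\rho_i,\rho_j\}$ for $i\neq j$. In the next two lemmas constants may depend on $c$, $\cA$ and $p$.

We use the Bourgain--Demeter theorem \cite{BD} in the following form. Take a boundedly overlapping family of balls of radius $\sim\kappa$ in a bounded part of $\R^m$, and the parts lying over them of the $O(\kappa^2)$-neighbourhood of an elliptic paraboloid. For $2\le p\le2+4/m$ their decoupling constant is $O_\e(\kappa^{-\e})$. The next argument is that of Pramanik and Seeger \cite{PS}.

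\begin{lemma}\label{BD}
Let $p\le p_c$. If the balls of an admissible family all have radius $\delta\rho$ and lie in a ball of radius $\rho$, then $\Dec\{\Theta(E_i)\}\le C_\e\delta^{-\e}$.
\end{lemma}

\begin{proof}
Using $T_B$, assume that the large ball is $B(0,1)$. Let $l=\lceil1/\e\rceil$ and $\kappa=\delta^{1/l}$. A smooth partition of unity in $A$ reduces us, at the cost $O(\kappa^{-2n})$, to $|A-A_0|\le\kappa^2$. If $|v|\le2$ and $0\le\varsigma\le\kappa^2$, the point $(A,b,\zeta)=\xi(A,v,\varsigma)$ satisfies
\[
b=A_0v+O(\kappa^2),\qquad \zeta=\langle A_0^{-1}b,b\rangle+O(\kappa^2).
\]
We may thus apply \cite{BD} in the variables $(b,\zeta)$. The maps $T_B$ do not change $A$, so a subfamily lying in a ball of radius $2\kappa^j$, $j<l$, decouples at the cost $O(\kappa^{-\e})$ into subfamilies lying in balls of radius $2\kappa^{j+1}$. After $l$ steps each subfamily has $O(1)$ members. The total cost is $O(\delta^{-(2n+1)\e})$.
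\end{proof}

\begin{lemma}\label{cover}
Let $\e>0$ and $Z\ge1$. An admissible family of $N$ sets satisfies $\Dec\{\Theta(E_i)\}\le C_{\e,Z}N^\e\sup\Dec\{\Theta(\widehat B)\}$, where the supremum is over $Z$-separated families of at most $N$ balls.
\end{lemma}

\begin{proof}
First, a subfamily with $|v_i-v_*|\le C\rho_i$ for some $v_*$ has a bounded constant. Indeed, at most one $E_i$ is within $c\rho_i/3$ of $(v_*,0)$. On the others the form \eqref{form} has size $\rho_i^2$, and there are $O(1)$ of them for each dyadic size. So \eqref{lac} applies.

Let $\#B$ be the number of indices $i$ with $v_i\in B$, and let $\Gamma=3Z+3$. For each $i$ there is $0\le t\le1/\e$ such that $B_i'=\Gamma^tB_i$ satisfies $\#(\Gamma B_i')\le N^\e\#B_i'$. Split the family into $O(\log 2N)$ classes in which $\#B_i'$ is constant up to a factor $2$. Within a class, $\Gamma B_i'$ contains at most $2N^\e$ pairwise disjoint balls $B_j'$.

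Select disjoint balls $B_a'$ greedily by decreasing radius, and attach each $i$ to an $a$ with $B_i'\subset3B_a'$. Colouring by increasing radius, we split the balls $3B_a'$ into $O(N^\e)$ classes which are $Z$-separated. Among the balls attached to one $a$, select disjoint ones greedily by increasing radius. There are at most $2N^\e$ of them, and each $2B_i'$ contains one of their centres. By the first paragraph, the sets attached to $a$ have constant $O(N^\e)$. The total loss is $O(N^{2\e}\log 2N)$.
\end{proof}

\section{Positive functions with spectrum in a wedge}

\subsection{The main inequality}

In this section $z=(y,t)\in\R^k\times\R$, with dual variables $(\eta,\zeta)$. We fix $p>2$ and put $\Phi(x)=\min\{x^2,x^p\}$. Constants depend only on $k$ and $p$.

For $\tau$ in a finite set we are given a velocity $u_\tau\in\R^k$ and functions $h_\tau,g_\tau\ge0$ in $L^2+L^p$. A \emph{simplex} is a list $T=(u_0,\dots,u_k)$ of affinely independent velocities, and $S_T$ is the matrix with columns $u_i-u_0$. Let $\Lambda,L$ be positive integers. A \emph{chain} is a sequence $\omega=(T_1,i_1,\dots,T_L,i_L,\tau)$, with simplices $T_j=(u_{j,0},\dots,u_{j,k})$ and $0\le i_j\le k$, such that, writing $S_j=S_{T_j}$,
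\begin{equation}\label{chain}
\begin{gathered}
|S_j^{-1}(u_\tau-u_{j,i_j})|\le2^{-6\Lambda},\qquad\|S_j^{-1}S_{j+1}\|\le2^{-6\Lambda},\\
\operatorname{Supp}(h_\tau-g_\tau)^\wedge\subset\{|\zeta+\langle\eta,u_\tau\rangle|\le|S_L^*\eta|\}.
\end{gathered}
\end{equation}
A \emph{full system} consists of one chain for each $(i_1,\dots,i_L)$, with $T_j$ depending only on $i_1,\dots,i_{j-1}$.

\begin{proposition}\label{wedge}
There is $\theta=\theta(k,p)>0$ such that the following holds for $\Lambda\ge\Lambda_0$, $L\ge L_0(\Lambda)$ and $D=\theta\Lambda L$. Let $\Xi$ be a set of at most $e^{D/4}$ chains, and $\lambda>0$. Let $U$ be the set of $z$ for which $\Xi$ contains a full system all of whose chains satisfy $h_\tau(z)>\lambda$. Then
\[
|U|\le\sum_\tau\int\Big[\Phi(e^{-D}h_\tau/\lambda)+\Phi(e^{2D}g_\tau/\lambda)\Big]dz .
\]
\end{proposition}

We shall split the entropy of a density concentrated on $U$ into a temporal and a spatial part. If the inequality fails, the functions $h_\tau$ force the spatial part to be large for every shape $S_j$. On the other hand, spatial variation seen from two different velocities produces temporal variation, and the total amount of the latter is limited.

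\subsection{Entropy and smoothing}

For $F,H\ge1$ in $1+L^1$, with $F$ bounded, put
\[
\mathcal R(F,H)=\int\Big(F\log\frac FH-F+H\Big),\qquad \Ent F=\mathcal R(F,1).
\]
The functional $\mathcal R$ is nonnegative and jointly convex. For a kernel $K$ and a matrix or scalar $S$, let $K_S=|\det S|^{-1}K(S^{-1}\cdot)$. We use the probability densities
\[
J(y)=c\,e^{-\sqrt{1+|y|^2}},\qquad K=J*J_{1/2}*J_{1/4}*\cdots=J*K_{1/2}.
\]
We have $|\nabla J|\le J$, $|\nabla^2J|\le CJ$ and $\int e^{|y|/2}K<\infty$. In particular, for $F\ge0$,
\begin{equation}\label{harnack}
J*F(y+y')\le e^{|y'|}\,J*F(y).
\end{equation}

\begin{lemma}\label{ent}
Let $F\ge1$ be bounded with $F-1\in L^1$.
\begin{enumerate}
\item On $\R^k$, the function $P=J*F$ satisfies $|\partial^\beta P|^2/P\le C\,[J*(F\log F)-P\log P]$ for $|\beta|=1,2$.
\item For the same $P$, $\ \Ent P-\Ent(J_2*P)\le C\int|\nabla P|^2/P$.
\item On $\R$, let $F_I$ be the mean of $F$ over the dyadic interval $I$ with centre $t_I$. Let $x_I=\int_{-1/2}^{1/2}\varphi(s)F(t_I+s|I|)\,ds$, where $\varphi$ is $1$-Lipschitz with mean zero. Then $\sum_I|I|\,x_I^2/F_I\le C\Ent F$.
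\end{enumerate}
\end{lemma}

\begin{proof}
For (1), $|\partial^\beta P(y)|\le C\int J(y-y')|F(y')-P(y)|\,dy'$, and Pinsker's inequality applies.

In (2), the left side is at most $\int J_2(y)\,\mathcal R(P(\cdot-y),P)\,dy$, the difference being $\mathcal R(J_2*P,P)$. By \eqref{harnack} and the inequality $x\log x-x+1\le C(1+|\log x|)(\sqrt x-1)^2$, we have $\mathcal R(P(\cdot-y),P)\le C(1+|y|)|y|^2\|\nabla\sqrt P\|_2^2$.

For (3), let $d_I$ be the difference of the means over the halves of $I$. Telescoping the entropy gives $\sum|I|d_I^2/F_I\le C\Ent F$. The Haar expansion gives $|x_I|\le C\sum_{I'\subset I}(|I'|/|I|)^2|d_{I'}|$. By Cauchy--Schwarz, $x_I^2/F_I\le C\sum_{I'\subset I}(|I'|/|I|)^2d_{I'}^2/F_{I'}$. Now sum over $I$.
\end{proof}

For $W$ on $\R^k\times\R$ and each dyadic interval $I$, put
\[
W[S,u]_I(y,s)=\big(K_{|I|S}*W(\cdot,t_I+s|I|)\big)(y+s|I|u),\qquad |s|\le\tfrac12 .
\]
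For a family $P=(P_I)$ of this type, and a family $F=(F_I)$ of functions of $y$, write
\[
\overline P=\int P\,ds,\quad x=\int(s,\,s^2-\tfrac1{12})P\,ds,\quad\pi=x/\overline P,\qquad \langle F\rangle=\sum_I|I|\int F_I\,dy .
\]
When $S=2^aS_j$, we denote by $\partial_i$ the derivative along the $i$-th column of $|I|S_j$, and $\nabla=(\partial_1,\dots,\partial_k)$. Apply Lemma \ref{ent}(1) at each fixed $t$ and telescope over $|I|$. For $P=W[2^aS_j,u]$ and any $u$ this gives
\begin{equation}\label{fisher}
\Big\langle\int\frac{|\partial^\beta P|^2}{P}\,ds\Big\rangle\le C4^{-a|\beta|}\Ent W,\qquad|\beta|=1,2.
\end{equation}

\subsection{The proof of Proposition \ref{wedge}}

Suppose that the inequality fails. The set $U$ has finite measure, so we may normalize $|U|=1$ by a dilation, and $\lambda=2e^D$. Then $\|h_\tau\|_{L^2+L^p}\le4e^{2D}$ and $\|g_\tau\|_{L^2+L^p}\le4e^{-D}$. Put
\[
h_\tau'=\min\{h_\tau,2e^{-4D}\},\qquad H_\tau=1+h_\tau-h_\tau',\qquad\mu=e^{6pD},\qquad M=7pD .
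\]
From $\int\Phi(h_\tau/2e^{2D})\le1$ we get $\|h'_\tau\|_{2p}\le2e^{-D}$ and $\int(H_\tau-1)\le\mu$.

For $z\in U$ choose a full system measurably, and let $\Pb_z$ be the uniform probability on it. Discard the chains which are never used. For each remaining chain pick one $\Pb_z$ which charges it, and let $\Pb$ be the average of these measures. Then $\Pb_z\le|\Xi|\,\Pb$. We regard $\omega$ as a random chain with law $\Pb$ and define
\[
W(z)=1+\mu\,\mathbf 1_U(z)\,\Pb_z(\omega)/\Pb(\omega).
\]
Thus $1\le W\le e^M$, $\E W=1+\mu\mathbf 1_U$ and $\E\Ent W\le M\mu$. Also $H_\tau\ge e^D$ wherever $W>1$.

Let $\mathcal F_j$ be generated by $T_1,i_1,\dots,T_j,i_j$, and $W_j=\E(W|\mathcal F_j)$. Under $\Pb$ and under each $\Pb_z$, the index $i_j$ is uniform given the entries before it. Hence \emph{$W_j$ does not depend on $i_j$}. Since $W\le|\Xi|\,\E W$ and $\E\Ent W_j\ge\Ent\E W$, we also have
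\begin{equation}\label{cost}
\E\Ent W-\E\Ent W_j\le(1+\mu)D/4 .
\end{equation}

\medskip\noindent\emph{Step 1: the spatial part is large.} We claim that for $j\le L/2$ and $a\ge\Lambda$,
\begin{equation}\label{lower}
4^a\,\E\big\langle|\nabla\overline P|^2/\overline P\big\rangle\ge cM\mu,\qquad P=W_j[2^aS_j,u_{j,0}].
\end{equation}
Given $u$, pass to the coordinates $(y-tu,t)$. Let $\mathsf K_b$ be convolution in $y$ with $K_{2^{a+b}S_j}$, and let $\mathsf E_b$ be the average in $t$ over dyadic intervals of length $2^b$. By telescoping, $\Ent W=\Sigma(W,u)+\mathcal T(W,u)$, where
\[
\Sigma=\sum_{b\in\mathbb Z}[\Ent\mathsf K_b\mathsf E_bW-\Ent\mathsf K_{b+1}\mathsf E_bW],\qquad
\mathcal T=\sum_{b\in\mathbb Z}[\Ent\mathsf K_b\mathsf E_{b-1}W-\Ent\mathsf K_b\mathsf E_bW].
\]
All terms are nonnegative, and $\mathcal T$ is convex in $W$. By Lemma \ref{ent}(2) it suffices to show $\E\Sigma(W_j,u_{j,0})\ge D\mu/2$.

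Take first $u=u_\tau$, and put $d_b=\mathsf K_b(\mathsf E_{b-1}-\mathsf E_b)$. Apply the successive averages to both arguments of $\mathcal R(W,H_\tau)$. It decreases at every step. At the $b$-th temporal step it decreases by the $b$-th term of $\mathcal T$ minus
\[
\int\mathsf K_b\mathsf E_{b-1}W\,\log\Big(1+\frac{d_bH_\tau}{\mathsf K_b\mathsf E_bH_\tau}\Big)\le\int\frac{d_bW\,d_bH_\tau}{\mathsf K_b\mathsf E_bH_\tau}\le\int|d_bW||d_bH_\tau| .
\]
With $\mathcal SF=(\sum_b|d_bF|^2)^{1/2}$ we obtain
\[
\mathcal T(W,u_\tau)\le\Ent W-\int W\log H_\tau+\mu+\int\mathcal SW\,\mathcal SH_\tau .
\]
By the martingale and Fefferman--Stein inequalities, $\mathcal S$ is bounded on $L^q$, $1<q<\infty$. In particular $\|\mathcal SW\|_q\le C_q\mu|\Xi|$.

Normalize $2^aS_j$ to the identity. By \eqref{chain}, $h_\tau-g_\tau$ has spectrum in $\{|\zeta|\le\delta|\eta|\}$ with $\delta=2^{-3\Lambda L}$. It is therefore fixed by a smooth multiplier $\Pi=\chi(\zeta/\delta|\eta|)$, which is bounded on $L^q$ uniformly in $\delta$. The bound $\|(\mathsf E_{b-1}-\mathsf E_b)F\|_2\le C2^b\|\partial_tF\|_2$ and Plancherel's theorem give $\|\mathcal S\Pi\|_{2\to2}\le C\delta$. By interpolation, $\|\mathcal S\Pi\|_{p\to p}\le C\delta^c$. Writing $H_\tau-1=(h_\tau-g_\tau)+g_\tau-h'_\tau$, we find for small $\theta$
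\[
\int\mathcal SW\,\mathcal SH_\tau\le C\mu e^{D/4}(\delta^ce^{2D}+e^{-D})\le\mu .
\]
Consequently $\E\mathcal T(W,u_\tau)\le\E\Ent W-D\mu+2\mu$.

Now move $u$ along the segment from $u_\tau$ to $u_{j,0}$. Let $Q_\pm$ be the means of $Q=W[2^aS_j,u]$ over $\pm s>0$. The derivative of $\mathcal T(W,u)$ is $\frac12\sum_\pm\langle\dot Q_\pm\log(Q_\pm/\overline Q)\rangle$. By \eqref{fisher}, $\langle\dot Q_\pm^2/Q_\pm\rangle\le C4^{-a}\Ent W$. Since $x\log^2x\le(x-1)^2$, also $\langle Q_\pm\log^2(Q_\pm/\overline Q)\rangle\le C\mathcal T\le C\Ent W$. So $\mathcal T$ changes by at most $C2^{-\Lambda}\Ent W$. By convexity of $\mathcal T$ and \eqref{cost},
\[
\E\Sigma(W_j,u_{j,0})\ge D\mu-2\mu-(1+\mu)D/4-C2^{-\Lambda}M\mu\ge D\mu/2 .
\]

\medskip\noindent\emph{Step 2: two convexity inequalities.} Let $N_j$ be the convolution of the kernels $K_{|I|2^{3\Lambda}S_l}$, $j<l\le L$, and put
\[
P_{j,a}=\E\big(N_j*W[2^aS_j,u_\tau]\,\big|\,\mathcal F_j\big),\qquad\Lambda\le a\le3\Lambda .
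\]
Consider the list $P_{1,3\Lambda},\dots,P_{1,\Lambda},P_{2,3\Lambda},\dots,P_{L,\Lambda}$, followed by the unsmoothed $W(y+s|I|u_\tau,t_I+s|I|)$. Each term comes from the next by a convolution in $y$ and a conditional expectation. The functions
\[
\mathcal B_1=\frac{|x|^2}{\overline P},\qquad\mathcal B_2=\frac{|x|^2}{\psi(\overline P)},\qquad\text{where }\psi(\rho)=\rho(2M-\log\rho),
\]
are convex in $(\overline P,x)\in[1,e^M]\times\R^2$. So $\E\langle\mathcal B_1\rangle$ and $\E\langle\mathcal B_2\rangle$ increase along the list. By Lemma \ref{ent}(3), applied on each line with velocity $u_\tau$, their last values are at most $CM\mu$ and $C\mu$. Hence
\begin{equation}\label{mj}
\sum_jm_j^2\le CM\mu,\qquad m_j^2:=\E\langle\mathcal B_1(P_{j,\Lambda})-\mathcal B_1(P_{j,3\Lambda})\rangle .
\end{equation}
For $a>\Lambda$ we have $P=J*P'$, where $P=P_{j,a}$, $P'=P_{j,a-1}$ and $J$ is suitably rescaled. Put $d=J*(\overline{P'}\log\overline{P'})-\overline P\log\overline P$. By Cauchy--Schwarz,
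\[
J*\mathcal B_2(P')\ge\frac{|x|^2}{\psi(\overline P)-d}\ge\mathcal B_2(P)+\frac{|\pi|^2d}{4M^2}.
\]
With Lemma \ref{ent}(1) this gives
\begin{equation}\label{bj}
\sum_j\sum_{\Lambda<a\le3\Lambda}b_{j,a}^2\le CM^2\mu,\qquad b_{j,a}^2:=4^a\,\E\big\langle|\pi|^2|\nabla\overline P|^2/\overline P\big\rangle .
\end{equation}
Finally, whenever $P=\kappa*P'$ for a probability kernel $\kappa$,
\begin{equation}\label{var}
\iint\kappa(y-y')\overline{P'}(y')|\pi'(y')-\pi(y)|^2dy\,dy'=\int\mathcal B_1(P')-\int\mathcal B_1(P).
\end{equation}
As $\overline P\nabla\pi=\int\nabla J(y-y')\overline{P'}(y')(\pi'(y')-\pi(y))\,dy'$ for $P=P_{j,a}$, $a>\Lambda$, it follows that
\begin{equation}\label{gradpi}
\E\langle\overline P|\nabla\pi|^2\rangle\le C4^{-a}m_j^2 .
\end{equation}

\medskip\noindent\emph{Step 3: comparing the vertices of a simplex.} Fix $j$. Given the entries up to $T_j$, let $P_a^i$ be the value of $P_{j,a}$ when $i_j=i$. The bounds of Step 2 hold for each fixed $i$, up to a factor $k+1$. Let $Q=W[2^aS_j,u_{j,0}]$ and $P=\E(Q|\mathcal F_j)$, as in \eqref{lower}. Recall that $P$ does not depend on $i_j$.

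Use coordinates in which $|I|S_j$ is the identity, with basis $e_1,\dots,e_k$, and set $e_0=0$, $\partial_0=0$. Then $P_a^i(y,s)$ is the conditional mean, given $i_j=i$, of $Q(y+se_i+X,s)$. Here the random vector $X$ accounts for $N_j$ and for $u_\tau-u_{j,i}$. By \eqref{chain}, the mean of $|X|^2e^{|X|}$ is $O(2^{-6\Lambda})$, uniformly in $\omega$ and $s$. By \eqref{harnack}, $\overline{P_a^i}\sim\overline P$ pointwise.

Put $\|F\|_a^2=\E\langle(\int|F|\,ds)^2/\overline P\rangle$. Taylor's formula bounds $|Q(y+se_i+X)-Q(y)-s\partial_iQ(y)|$ by
\[
\int_0^1\big(|X||\nabla Q(y+se_i+\vartheta X)|+|\nabla^2Q(y+\vartheta se_i)|\big)\,d\vartheta ,
\]
and there is a similar bound for $\nabla Q(y+X)-\nabla Q(y)$. We use \eqref{harnack}, \eqref{fisher} and the joint convexity of $F^2/Q$. Since $a\le3\Lambda$, we get
\begin{equation}\label{taylor}
\|P_a^i-P-s\partial_iP\|_a+\|\nabla P_a^0-\nabla P\|_a\le C4^{-a}\sqrt{M\mu},\qquad\|\nabla P\|_a\le C2^{-a}\sqrt{M\mu}.
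\end{equation}

Let $x,\pi$ now refer to $P_a^0$. For $1\le i\le k$ put
\[
Y_a=\int(s-\pi_1)P_a^i\,ds=\overline{P_a^i}\,\big(\pi_1(P_a^i)-\pi_1(P^0_a)\big).
\]
Since $\int(s-\pi_1)P_a^0\,ds=0$, \eqref{taylor} yields $\|Y_a\|_a\le C2^{-a}\sqrt{M\mu}$ and
\[
\big\|Y_a-\tfrac1{12}\partial_i\overline{P}-\partial_ix_2+\pi_1\partial_ix_1\big\|_a\le C4^{-a}\sqrt{M\mu}.
\]
Apply \eqref{var} to $P_{3\Lambda}^i=\kappa*P_a^i$ and to $P^0_{3\Lambda}=\kappa*P_a^0$. The two weights $\kappa(y-y')\overline{P'}(y')$ are comparable, so the triangle inequality gives
\[
\|Y_a\|_a\le C(m_j+\|Y_{3\Lambda}\|_{3\Lambda})\le C\big(m_j+2^{-3\Lambda}\sqrt{M\mu}\big).
\]
By \eqref{bj} and \eqref{gradpi}, $\|\partial_ix\|_a\le C2^{-a}(b_{j,a}+m_j)$. Altogether, for $\Lambda<a\le2\Lambda$,
\[
4^a\|\nabla\overline P\|_a^2\le C\big(2^{4\Lambda}m_j^2+b_{j,a}^2+4^{-\Lambda}M\mu\big).
\]
Average over these $a$ and over $j\le L/2$. By \eqref{lower}, \eqref{mj} and \eqref{bj},
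\[
c\le C\Big(\frac{2^{4\Lambda}}L+\frac M{\Lambda L}+4^{-\Lambda}\Big).
\]
Since $M/\Lambda L=7p\theta$, this is false if $\theta$ is small, $\Lambda$ is large and $L\ge L_0(\Lambda)$. \qed

\section{Decoupling over thin sets}

\subsection{Thin sets and velocities}

\begin{definition}\label{thin}
A finite set $X\subset\R^m$ is \emph{$(\alpha,C_0)$-thin of depth $\ell$} if it carries an ultrametric $\varrho$ with the following properties.
\begin{enumerate}
\item $|x-y|\le\varrho(x,y)\le C_0|x-y|$.
\item For $\lambda\ge1$, a closed $\varrho$-ball of radius $\lambda\delta$ is a union of at most $C_0\lambda^\alpha$ balls of radius $\delta$.
\item There are successively finer partitions $\cP_0=\{X\},\cP_1,\dots,\cP_\ell$ into $\varrho$-balls, the last into points, such that a member of $\cP_i$ contains at most $C_02^j$ members of $\cP_{i+j}$.
\end{enumerate}
\end{definition}

Subsets of thin sets are thin. For a ball $B$ of radius $\rho$, put
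\[
\Theta^*(B)=\{\xi(A,v,\varsigma):A\in\cA,\ v\in B,\ |\varsigma|\le\rho^2\}\supset\Theta(\widehat B).
\]

\begin{proposition}\label{thindec}
Given $\beta>0$ and $2\le p<\infty$, there is $\alpha>0$ with the following property. For all $C_0$ and $\cA$ there are $Z$ and $C$ such that $\Dec\{\Theta^*(B_i)\}\le C2^{\beta\ell}$ whenever the $B_i$ are $Z$-separated and their centres form an $(\alpha,C_0)$-thin set of depth $\ell$.
\end{proposition}

Let $t$ be the physical coordinate dual to the last coordinate of $\xi$. Put $|z|_B=\|T_B^*z\|_\infty$, and define the polytope of \emph{velocities} of $B$ by
\[
\cV(B)=\{w:\ t(w)=1,\ |w|_B\le\rho^2\}.
\]
If $B$ is centred at $0$, this is the set of points $(X,x,1)$ with $\|X\|_\infty\le\rho^2$ and $\|x\|_\infty\le\rho$. Reducing to this case, one checks the following.
\begin{enumerate}
\item[(V1)] If $B'\subset2B$, then $|z|_{B'}\le C|z|_B$ and $\cV(B')\subset\cV(CB)$.
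\item[(V2)] If $w,w',w''\in\cV(B)$, then $w+s(w'-w'')\in\cV((1+2|s|)B)$.
\item[(V3)] If $w\in\cV(B)$, then
\[
\xi(A,v,\varsigma)\cdot w=\langle A(v-v_B),v-v_B\rangle+\varsigma+O(\rho|v-v_B|+\rho^2).
\]
\end{enumerate}
For large $Z$, (V3) shows that if $i\ne j$, $w_i\in\cV(B_i)$ and $w_j\in\cV(B_j)$, then
\begin{equation}\label{sign}
\xi\cdot w_i<0<\xi\cdot w_j\qquad\text{for all }\xi\in\Theta^*(B_i)-\Theta^*(B_j).
\end{equation}
Rescaling a fixed Schwartz function by $T_B$ gives functions $\phi_B$, bounded in $L^1$, with $\widehat\phi_B=1$ near $\Theta^*(B)$. We take $\widehat\phi_B$ supported in the box $\Theta^*(2B)$ of a slightly larger compact set $\cA'$.

We prove Proposition \ref{thindec} by induction on $k$, under the additional hypothesis that an affine subspace $\Af\subset\{t=1\}$ of dimension $k$ contains a point $w_i$ of each $\cV(B_i)$. For $k=n-1$ this is no restriction. For $k=0$ there is only one ball, by \eqref{sign}.

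Let $k\ge1$, and choose coordinates on the span of $\Af$ so that $\Af=\R^k\times\{1\}\simeq\R^k$. It is enough to treat large $p$. Indeed, one applies that case to the enlarged boxes and interpolates the operator $(f_i)\mapsto\sum\phi_{B_i}*f_i$ with $p=2$, where the boxes are disjoint.

\subsection{Broad and narrow parts}

Put $\e=\beta/12$ and $l=\lceil2k/\e\rceil$. Take $p>4$ large in terms of $n$ and $\e$, and $\theta=\theta(k,p)$ from Proposition \ref{wedge}. For a large integer $j$ set
\[
R=C_02^j,\qquad\Lambda=\lceil4(2k+3)l\,\theta^{-1}\log R\rceil,\qquad\Gamma=2^{7\Lambda}.
\]
Then $\Gamma\le R^{C_1}$ with $C_1=C_1(k,\e,p)$. Choose $\alpha\le\e/4C_1$ so small that the induction hypothesis holds with $\e$ in place of $\beta$. This $\alpha$ is independent of $C_0$ and $\cA$. Given these, we take $j$ large, then $L$ large, and $Z\ge\Gamma^2$. Let $\mathcal D(\ell)$ be the best constant for depth $\ell$. It is finite since there are at most $C_02^\ell$ balls. Assume $\ell\ge jlL$.

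The members of $\cP_0,\cP_j,\dots,\cP_{jlL}$ are the nodes of a tree with $lL$ generations, in which a node has at most $R$ children. Nodes of the last generation are called \emph{terminal}. For a node $\tau$ other than the root, let $\delta_\tau=\varrho(\tau,X\setminus\tau)$; if $\tau=X$, let $\delta_\tau$ be a fixed number exceeding all distances and all $\Gamma^2\rho_i$. Split $\tau$ into at most $C_0\Gamma^{2\alpha}\le R^\e$ numbered balls of radius $\delta_\tau\Gamma^{-2}$. Each point of $X$ receives $lL$ numbers. At the cost $R^{\e lL}$, we keep only the points with a given sequence of numbers.

Choose $v_\tau\in\tau$ and put $B_\tau=B(v_\tau,2\delta_\tau\Gamma^{-2})$. For $v_i\in\tau$ we have $\rho_i\le\delta_\tau/Z$, so $B_i\subset B_\tau$. Also $B_\tau\subset2B_\sigma$ if $\tau$ descends from $\sigma$. For the children of a node, the balls $\Gamma B_\tau$ are $\Gamma/2C_0$-separated and their centres form an $(\alpha,C_0)$-thin set of depth $j$. Let $\cV_\tau\subset\Af$ be the convex hull of the $w_i$ with $v_i\in\tau$, and fix $u_\tau\in\cV_\tau$.

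A hyperplane of $\Af$ \emph{hits} $\tau$ if it meets $\cV(\Gamma B_\tau)$. By (V1) and (V2), if the zero set of a nonconstant affine function $\varphi$ on $\Af$ does not hit $\tau$, then
\begin{equation}\label{miss}
\varphi(u')/\varphi(u)=1+O(\Gamma^{-1})\qquad\text{for all }u,u'\in\cV_\tau .
\end{equation}
The children of $\sigma$ hit by one hyperplane form a \emph{narrow} family. Whether $\tau$ is hit depends only on the signs of $\varphi$ at the $O_n(1)$ vertices of $\Af\cap\cV(\Gamma B_\tau)$. So there are $O(R^{k+1})$ narrow families.

A probability on the children of $\sigma$ is \emph{spread} if it gives mass at most $\kappa=(k2^{k+1})^{-1}$ to each narrow family. \emph{A set of children carrying no spread probability is covered by $n_0=n_0(n)$ narrow families.} This is a standard argument \cite{AK}. By the minimax theorem, there is a random hyperplane hitting each of these children with probability at least $\kappa$. The events in question are Boolean combinations of $O_n(1)$ half-spaces in the coefficients of $\varphi$, so they have bounded VC dimension. The theorem of Haussler and Welzl \cite{HW} says that a family of events of probability at least $\kappa$ and VC dimension at most $d$ is pierced by $C(d,\kappa)$ points, which proves the assertion.

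Let $f_i$ have spectrum in $\Theta^*(B_i)$, and put $f_\tau=\sum_{v_i\in\tau}f_i$. For terminal $\tau$, let $\omega_\tau$ be the probability density proportional to $(1+|z|_{B_\tau})^{-n-1}$, and put
\[
h_\tau=\omega_\tau*|f_\tau|^2,\qquad g_\tau=\omega_\tau*\sum_{v_i\in\tau}|f_i|^2 .
\]
Then $|f_\tau|^2\le Ch_\tau$, because $f_\tau=\phi_{B_\tau}*f_\tau$. For any node $\sigma$ let $a_\sigma^2=\sum\|f_\tau\|_p^2$ and $H_\sigma^0=\max h_\tau$, over the terminal $\tau\subset\sigma$. For $i\ge1$ let $H_\sigma^i=0$ if $\sigma$ is terminal, and otherwise
\[
H_\sigma^i=\max\Big\{\max_{\tau}H_\tau^i,\ \max_{\mathsf p\ \mathrm{spread}}\ \min_{\tau\in\operatorname{Supp}\mathsf p}H_\tau^{i-1}\Big\},
\]
where $\tau$ runs over the children of $\sigma$. By (V1), $H_\sigma^i(z+z')\le C(1+|z'|_{B_\sigma})^{n+1}H_\sigma^i(z)$. Therefore
\begin{equation}\label{loc}
|\phi_{B_\sigma}|*(H_\sigma^i)^{1/2}\le C(H_\sigma^i)^{1/2}.
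\end{equation}

\begin{lemma}\label{BN}
If $\sigma$ has $d$ generations below it and $i\ge0$, there is $G_\sigma^i\ge0$ with
\[
|f_\sigma|\le G_\sigma^i+R^{2d+1}(H_\sigma^i)^{1/2},\qquad\|G_\sigma^i\|_p\le R^{3\e d+i}a_\sigma .
\]
\end{lemma}

\begin{proof}
Take $G^0_\sigma=0$, and $G_\sigma^i=|f_\sigma|$ if $d=0<i$. For $d,i\ge1$ we use induction on $d$. For each child $\tau$, truncate $f_\tau$ to a function $f'_\tau$ with $|f_\tau'|\le G_\tau^i$ and $|f_\tau-f_\tau'|\le R^{2d-1}(H_\tau^i)^{1/2}$. By \eqref{loc},
\[
|f_\tau-\phi_{B_\tau}*f'_\tau|\le CR^{2d-1}(H_\sigma^i)^{1/2}.
\]
At a given point, the children with $H_\tau^{i-1}>H_\sigma^i$ carry no spread probability. So they lie in a union $\mathcal U$ of $n_0$ narrow families. The children outside $\mathcal U$ satisfy $|f_\tau|\le G_\tau^{i-1}+R^{2d-1}(H_\sigma^i)^{1/2}$. We may therefore take
\[
G_\sigma^i=\max_{\mathcal U}\Big|\sum_{\tau\in\mathcal U}\phi_{B_\tau}*f_\tau'\Big|+\sum_\tau G_\tau^{i-1}.
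\]
The case $k-1$ of the proposition, for $\cA'$ and the balls $\Gamma B_\tau$, decouples each $\mathcal U$ with constant $CR^\e$. Bounding the maximum by an $\ell^p$ sum, we get
\[
\|G_\sigma^i\|_p\le\big(CR^{\e+(k+1)n_0/p}+R^{-1/2}\big)R^{3\e(d-1)+i}a_\sigma .
\]
This suffices if $p\ge(k+1)n_0/\e$ and $R$ is large.
\end{proof}

\begin{lemma}\label{simplex}
If $H_\sigma^{i+k}(z)>\lambda>0$, then $\sigma$ has proper descendants $\tau_0,\dots,\tau_k$ with $H^i_{\tau_a}(z)>\lambda$ such that $T=(u_{\tau_0},\dots,u_{\tau_k})$ is a simplex and $|S_T^{-1}(u-u_{\tau_a})|\le C\Gamma^{-1}$ for all $u\in\cV_{\tau_a}$.
\end{lemma}

\begin{proof}
Some node at or below $\sigma$ has a spread probability carried by children with $H^{i+k-1}(z)>\lambda$. Draw two children independently from it. Repeat the procedure from each of them, $k$ times in all. We obtain nodes $\tau_e$, $e\in\{0,1\}^k$, with $H^i_{\tau_e}(z)>\lambda$. Write $u_e=u_{\tau_e}$. Let $\sigma_{e,b}$ be the node drawn at step $b$ on the way to $\tau_e$, and let $e^b$ be $e$ with its $b$-th digit changed.

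For $1\le b\le k$ choose, by a fixed rule, a hyperplane $\{\varphi_{e,b}=0\}$ through $u_{e^1},\dots,u_{e^b}$. Given the first $b-1$ steps, this hyperplane is independent of $\sigma_{e,b}$. So it hits $\sigma_{e,b}$ with probability at most $\kappa$. As $k2^k\kappa<1$, there is an outcome in which no such hit occurs.

Fix $e$ and normalize $\varphi_{e,b}(u_e)=1$. By \eqref{miss}, $\varphi_{e,b}=1+O(\Gamma^{-1})$ on $\cV_{\sigma_{e,b}}$. This set contains $\cV_{\tau_e}$ and the points $u_{e^c}$ with $c>b$. Thus the matrix $\big(\varphi_{e,b}(u_e)-\varphi_{e,b}(u_{e^c})\big)_{b,c}$ is within $O(\Gamma^{-1})$ of the triangular matrix of ones. It follows that the vectors $u_e-u_{e^c}$ form a basis, in which $\cV_{\tau_e}-u_e$ has coordinates $O(\Gamma^{-1})$. Finally, take a simplex $T$ of maximal volume with vertices among the $u_e$. By Cramer's rule, $|S_T^{-1}(u_e-u_{e'})|\le C$ for all $e,e'$.
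\end{proof}

\subsection{The proof of Proposition \ref{thindec}}

Fix $z$ and $\lambda>0$. A \emph{tower} of height $0$ below $\sigma$ is a terminal node $\tau\subset\sigma$ with $h_\tau(z)>\lambda$. A tower of height $b\ge1$ consists of descendants $\tau_0,\dots,\tau_k$ with the simplex property of Lemma \ref{simplex}, all lying fewer than $l$ generations below a common node, and of a tower of height $b-1$ below each of them. A tower contains towers of all smaller heights.

If $\sigma$ has $d$ generations below it and $H_\sigma^{ki}(z)>\lambda$, there is a tower of height at least $i-\lfloor d/l\rfloor$ below $\sigma$. This follows by induction on $i$. Apply Lemma \ref{simplex}. If some $\tau_a$ is $l$ or more generations below $\sigma$, use the tower below $\tau_a$. Otherwise join the towers below the $\tau_a$.

Let $H=H^{2kL}_{\rm root}$. Where $H>\lambda$ there is a tower of height $L$, and its branches form a full system in the sense of \S3. The first line of \eqref{chain} holds because the sets $\cV_\tau$ are nested and $C\Gamma^{-1}\le2^{-6\Lambda}$. By \eqref{sign}, every frequency of $h_\tau-g_\tau$ vanishes at some point of $\cV_\tau$. This gives the second line, on each coset of the span of $\Af$.

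A branch is determined by its terminal node, the generations at which it meets its simplices, the indices $i_1,\dots,i_L$, and the other vertices. Each of these vertices has at most $lR^l\le R^{2l}$ possible positions. So the number of possible chains is at most
\[
R^{lL}\,2^{lL}\,\big((k+1)R^{2kl}\big)^L\le R^{(2k+3)lL}\le e^{D/4}.
\]
Apply Proposition \ref{wedge} on almost every coset. Integrate over the cosets, and against $\lambda^{p/2-1}d\lambda$. Since $2<p/2<p$,
\[
\|H\|_{p/2}\le Ce^{-D}a_{\rm root}^2+Ce^{2D}\sum_i\|f_i\|_p^2 .
\]
Now $e^{-D}\le R^{-20lL}$ and $2kL\le\e lL$, so Lemma \ref{BN} gives
\[
\|f_{\rm root}\|_p\le2R^{4\e lL}a_{\rm root}+C'\Big(\sum_i\|f_i\|_p^2\Big)^{1/2},
\]
with $C'$ independent of $\ell$. Terminal nodes are thin of depth $\ell-jlL$. Recalling the cost of the initial selection, we obtain
\[
\mathcal D(\ell)\le R^{6\e lL}\,\mathcal D(\ell-jlL)+C''.
\]
Since $R\le4^j$, this gives $\mathcal D(\ell)\le C2^{12\e\ell}=C2^{\beta\ell}$. \qed

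\section{Littlewood--Paley inequalities and Hardy spaces}

\subsection{The proof of Theorem \ref{th3}}

\begin{proposition}\label{fibre}
If $2\le p\le p_c$, an admissible family of $N$ sets satisfies $\Dec\{\Theta(E_i)\}\le C(c,\cA,p,\e)N^\e$.
\end{proposition}

\begin{proof}
Let $\eta\le\frac12$ be the infimum of the exponents for which such a bound holds for every $c$. Suppose $\eta>0$, and take $\alpha$ from Proposition \ref{thindec} with $\beta=\eta/4$. We choose $\e$ small, then a large integer $a$, then $b=2^{a/\alpha}$, and finally $Z\ge b$ large.

By Lemma \ref{cover}, at the cost $CN^\e$ we may consider $Z$-separated balls. A theorem of Mendel and Naor \cite[Theorem 1.1]{MN} says that an $N$-point metric space has a subset of at least $N^{1-\e}$ points which is equivalent to an ultrametric space with distortion $128/\e$. Applying it repeatedly, at the cost $CN^{2\e}$ we may assume that the set $X$ of centres has an ultrametric with $|x-y|\le\varrho(x,y)\le128\e^{-1}|x-y|$.

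Form the tree of closed $\varrho$-balls with radii in $b^{\mathbb Z}$, starting from $X$ and stopping each branch at its first singleton. To a node $Q$ of radius $\delta$ attach the set $\bigcup_{v_i\in Q}\widehat B_i$. It lies in $\widehat B$ for a ball $B$ of radius $2\delta$. Disjoint nodes give an admissible family whose constant depends only on $\e$.

The \emph{order} of a node is $\lfloor\log_2|Q|\rfloor$, and $\ell$ denotes the order of $X$. The nodes of order $x$ inside a maximal node of order $x$ are nested; call them a \emph{string}. An edge is \emph{steep} if the order drops along it by at least $a$. The \emph{signature} of a point of $X$ lists the orders $(x_1,y_1),\dots,(x_t,y_t)$ at the upper and lower ends of the steep edges leading to it. Since $t\le\ell/a$, there are at most $C2^{\e\ell}$ signatures when $a$ is large. We keep the points of one signature, without changing the orders, and put $S=\sum(x_i-y_i)$. We bound their decoupling constant in two ways.

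\emph{First bound.} Start from a node of order $y_{i-1}$, where $y_0=\ell$. It contains at most $2^{y_{i-1}-x_i+1}$ maximal nodes of order $x_i$. We decouple into them at the cost $C_\e2^{(\eta+\e)(y_{i-1}-x_i)}$.

Let $Q_0\supset\dots\supset Q_h$ be the string in one of them, with radii $\delta_0>\dots>\delta_h$, and take $v_*\in Q_h$. On the boxes of $Q_j\setminus Q_{j+1}$ the form \eqref{form} takes values in $[c_\e\delta_{j+1}^2,C\delta_j^2]$, and on those of $Q_h$ in $[0,C\delta_h^2]$. By \eqref{lac}, these groups decouple at the cost $C_\e$. Lemma \ref{BD} then takes us to the children of order $y_i$, at the cost $C_{\e,\alpha}b^{\alpha\e}=C_{\e,\alpha}2^{a\e}$.

After $t$ such stages we pass to the points, at the cost $C_\e2^{(\eta+\e)y_t}$. For large $a$ the product of all costs is at most $C2^{(\eta+\e)(\ell-S)+2\e\ell}$.

\emph{Second bound.} A string of order $x_i$ has at most $2^{x_i-y_i+1}$ children of order $y_i$. Number them, and sort the points by the sequence of numbers they receive. There are at most $2^{S+t}\le4^S$ classes. In a class, at most one steep edge leaves each string.

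We claim that a class is $(\alpha,C_0)$-thin of depth $\ell$, with $C_0=C_0(a,\e)$. A node has fewer than $2^a$ children along edges which are not steep. So at most $2^a=b^\alpha$ of its children meet the class, which gives Definition \ref{thin}(2). For (3), let $\cP_i$ consist of the traces of the maximal nodes of order at most $\ell-i$. Inside one of them, at most $2^{j+a+1}$ members of $\cP_{i+j}$ are reached by an edge which is not steep, since these have order greater than $\ell-i-j-a$. At most $2^{j+1}$ are reached by a steep edge, since this bounds the number of strings of order greater than $\ell-i-j$. By Proposition \ref{thindec}, the decoupling constant is at most $C4^S2^{\eta\ell/4}$.

Use the first bound if $S>\eta\ell/8$ and the second otherwise. We get
\[
\eta\le4\e+\max\{(\eta+\e)(1-\eta/8)+2\e,\ \eta/2\},
\]
which is false for small $\e$.
\end{proof}

We now prove Theorem \ref{th3} by induction on the rank. For the half-line it holds for all $2\le p<\infty$, by \eqref{lac}. If $\Omega_0$ has rank at least $2$, its critical exponent exceeds that of $\Omega$.

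The automorphisms in \S2.1 generate a group which is transitive on $\Omega$ and acts on the coordinate $A$ by automorphisms of $\Omega_0$. So $B_R(\xi_j)$ projects into an invariant ball of $\Omega_0$ of bounded radius. Group the indices according to a nearest point of a lattice of $\Omega_0$. By the induction hypothesis, the groups decouple at the cost $CN^\e$.

In one group, an automorphism brings all the coordinates $A$ into a fixed compact set $\cA$. Write $\xi_j=\xi(A_j,v_j,h_j^2)=T_{B(v_j,h_j)}\xi(A_j,0,1)$. By compactness, $B_R(\xi_j)\subset\Theta(E_j)$, where
\[
E_j=B(v_j,Ch_j)\times[h_j/C,\,Ch_j].
\]
If $\dist(E_i,E_j)\le\max\{h_i,h_j\}/2C$, then $h_i\sim h_j$ and $|v_i-v_j|\lesssim h_i$. So $\xi_i$ and $\xi_j$ are at bounded invariant distance, which happens for $O(1)$ indices $j$ for each $i$. Hence the $E_j$ split into $O(1)$ admissible families, and Proposition \ref{fibre} concludes the proof. \qed

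\subsection{The positive parts of Theorems \ref{th1} and \ref{th2}}

For $s\le p\le2$, \eqref{LP} is \cite[Lemma 4.8]{BBGR}. Let $2\le p\le p_c$ and $s<2$. Normalize $\sum\|f_j\|_p^s=1$ and arrange the norms in decreasing order, so that $\|f_j\|_p\le j^{-1/s}$. Theorem \ref{th3}, applied to the blocks $2^l\le j<2^{l+1}$, gives
\[
\Big\|\sum f_j\Big\|_p\le C\sum_{l\ge0}2^{l(\e+1/2-1/s)}\le C'
\]
when $\e<1/s-1/2$. The same holds for balls of radius $4$.

Take $\chi_j$, bounded in $L^1$, with $\widehat\chi_j=1$ on $B_2(\xi_j)$ and supported in $B_4(\xi_j)$. The operator $(f_j)\mapsto\sum\chi_j*f_j$ maps $\ell^s(L^{p_c})$ to $L^{p_c}$ for $s<2$, and $\ell^1(L^\infty)$ to $L^\infty$. Interpolation gives \eqref{LP} for $p>p_c$ and $s<s_p$.

By \cite[\S3.4]{BBGR}, $\|\mathcal F^{-1}(\widehat\chi_je^{-(y|\cdot)})\|_1\le Ce^{-c(y|\xi_j)}$ for $y\in\overline\Omega$. Hence \eqref{LP} with $s=q$ gives
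\[
\|\mathcal L\widehat f(\cdot+iy)\|_p^q\le C\sum_je^{-\gamma(y|\xi_j)}\|f*\psi_j\|_p^q .
\]
Integrating in $y$ proves Theorem \ref{th2}(1). Taking the supremum proves \eqref{ext} for $\nu=0$.

For $\nu>\frac nr-1$, \cite[Proposition 4.11]{BBGR} states that \eqref{LP} implies \eqref{ext} when $q<\min\{sq_\nu,\widetilde q_{\nu,p}\}$, where $\widetilde q_{\nu,p}=(\nu+\frac nr-1)/(\frac n{rp'}-1)_+$. Since $s_pq_\nu=\min\{pq_\nu,2q_\nu,\widetilde q_{\nu,p}\}$, every $q<s_pq_\nu$ is obtained. \qed

\subsection{Necessary conditions}

For $\nu>\frac nr-1$, the failure of \eqref{ext} when $q\ge s_pq_\nu$ is shown in \cite[\S\S3.4, 4.4]{BBGR}. For $\nu=0$, letting $y\to0$ shows that \eqref{ext} implies \eqref{LP}, with $s=q$, for Schwartz functions. It remains to test \eqref{LP}, which we do with examples like those of \cite{BBGR}.

Translating $N$ functions of norm one far apart gives $s\le p$. Taking $f_j=\pm e^{i(\xi_j|\cdot)}\varphi$, with $\widehat\varphi$ supported near $0$, Khintchine's inequality gives $s\le2$.

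Finally, let $s>1$. Let $\widehat\varphi_j\ge0$ be the image of a fixed bump function under an automorphism taking its centre to $\xi_j$. Then $\|\varphi_j\|_p\sim\Delta(\xi_j)^{n/rp'}$ and $\int\widehat\varphi_j\sim\Delta(\xi_j)^{n/r}$. Pair the finite sums $\sum_{|\xi_j|\le1}c_j\varphi_j$, $c_j\ge0$, with a Schwartz function whose Fourier transform equals $1$ on a large ball. By duality, \eqref{LP} implies
\[
\sum_{|\xi_j|\le1}\Delta(\xi_j)^{ns'/rp}<\infty .
\]
The function $\Delta^{\alpha-n/r}$ is integrable near $0$ in $\Omega$ only if $\alpha>\frac nr-1$ \cite[Ch.~VII]{FK}. So $s'>2p/p_c$. For $p\ge p_c$ this means $s<s_p$, which completes the proofs of Theorems \ref{th1} and \ref{th2}. \qed

\end{document}
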